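\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Rigidity of the tangent bundle of a hyper-K\"ahler manifold]
{Rigidity of the tangent bundle and positivity of $\ch_4$ for hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
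Let $X$ be any compact irreducible hyper-K\"ahler manifold of dimension at least four. We prove that $\Ext^1(T_X,T_X)\cong H^{2,1}(X)$ and that every non-zero class in this group is obstructed. So the deformation space of $T_X$ is always a single point, and it is reduced exactly when $b_3(X)=0$. The main step is a proof, in all dimensions, that the generalized Fujiki constant of $\ch_4$ is positive, as conjectured by Sawon and by Beckmann and Song. The same method gives explicit bounds on $b_3(X)$ and on all Chern numbers of $X$ in terms of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a compact irreducible hyper-K\"ahler manifold of complex dimension $N=2n\ge4$, with tangent bundle $T$, cotangent bundle $\Omega$ and Betti numbers $b_i$.

\subsection*{Deformations of the tangent bundle}
The tangent bundle is the basic example of a stable hyperholomorphic bundle. On a K3 surface it moves in a smooth family of dimension $90$. In higher dimension two results were known, both for fourfolds.
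\begin{itemize}
\item Gavran \cite{Gav} proved that $\Ext^1(T,T)=0$ for $X$ of $\mathrm{K3}^{[2]}$-type. The same was expected for $\mathrm{K3}^{[n]}$-type for all $n\geq 2$; see \cite[\S1]{Bot}.
\item Bottini \cite{Bot} constructed classes in $\Ext^1(T,T)$ with non-zero Yoneda square for $X$ of $\mathrm{Kum}_2$-type. This gave the first obstructed stable hyperholomorphic bundle.
\end{itemize}
We settle the question for every $X$, of known deformation type or not. Let $\Def(T)$ be the Kuranishi space of $T$ on the fixed manifold $X$.

\begin{Main}\label{A}\leavevmode
\begin{enumerate}
\item $H^1(X,\Sym^2T)=0$. Hence $\Ext^1(T,T)\cong H^1(X,\Omega^2)$ has dimension $b_3/2$.
\item Every non-zero $\gamma\in\Ext^1(T,T)$ has non-zero Yoneda square. Hence $\Def(T)$ is a single point, which is reduced if and only if $b_3=0$.
\item If $X$ is of type $\mathrm{K3}^{[n]}$, $\mathrm{OG6}$ or $\mathrm{OG10}$, then $\Ext^1(T,T)=0$. If $X$ is of type $\mathrm{Kum}_n$, then
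\[
\Def(T)\cong\Spec\C[x_1,\dots,x_4]/(x_1,\dots,x_4)^2 .
\]
\end{enumerate}
\end{Main}

\subsection*{Positivity of $\ch_4$}
Let $q$ be the Beauville--Bogomolov--Fujiki form. A characteristic class $a\in H^{4k}(X)$ has a generalized Fujiki constant $C(a)$, defined by
\[
\int_Xa\,x^{2n-2k}=C(a)\,q(x)^{n-k}\qquad\text{for all }x\in H^2(X,\C);
\]
see \cite[Theorem 2.1]{BS}. The constants $C(1)$ and $C(c_2)$ are positive. Define $D>0$ and $\kappa$ by
\begin{equation}\label{kappa}
D=\frac{(2n-1)\,C(c_2)^2}{(2n-3)\,C(1)},\qquad C(\ch_4)=\frac5{12}\,\kappa D .
\end{equation}
Sawon \cite{Saw}, in the language of Rozansky--Witten invariants, and Beckmann and Song \cite{BS} conjectured that $C(\ch_4)>0$. This was known for $n=2$ and for the known deformation types; see \cite[\S1]{BS}. Our proof of Theorem \ref{A} needs it in general.

\begin{Main}\label{B}
For every $X$ we have $C(\ch_4)>0$. More precisely,
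\[
\kappa\ \ge\ \frac1{(2n+1)(n+3)} .
\]
\end{Main}

Equality holds for $\mathrm{K3}^{[2]}$-type, where $\kappa=1/25$. By \cite[Theorem 1.1]{BS}, Theorem \ref{B} implies that the Riemann--Roch polynomial $A_0q^n+A_1q^{n-1}+A_2q^{n-2}+\cdots$ of $X$ always satisfies the strict Newton inequality $2nA_0A_2<(n-1)A_1^2$.

\subsection*{Topological consequences}

\begin{Main}\label{C}
For every $X$ we have $b_2\le 2n^2+5n+5$. Moreover,
\[
b_3\le 4+\frac{96}{b_2+1}\ \ (n=3),\qquad
b_3\le 18+\frac{72}{b_2+5}\ \ (n=4),\qquad
b_3<(2n-2)(2n-5)\ \ (n\ge5).
\]
If $n\ge3$ and $b_3\ne0$, then $b_2<6+4\log_2n$. If $n=3$ and $b_3\neq0$, then $b_2\le7$.
\end{Main}

The last statement is sharp, by $\mathrm{Kum}_3$. It improves the bound $b_2\le18$ for such sixfolds in \cite[Theorem 1.2]{FWWZ}. We know of no earlier explicit upper bound for $b_3$ in arbitrary dimension.

The quadratic bound on $b_2$ is not a numerical record. One has $b_2\le23$ for $n=2$ \cite{Guan} and for $n=3$ \cite{FWWZ}. For $n\ge5$, the paper \cite{Lin} proves $b_2\le 8n+13$, assuming a proposition from a recent preprint on Lagrangian fibrations. We state our bound because it is unconditional and uses no fibrations.

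\begin{Main}\label{D}
Every Chern number of $X$ satisfies
\[
\Bigl|\int_Xc_{i_1}\cdots c_{i_l}\Bigr|\ \le\ 64^n(3n^3)^{n(n+1)/2}\int_X\td^{1/2}\ <\ 64^n(3n^3)^{n(n+1)/2}.
\]
In particular, compact irreducible hyper-K\"ahler manifolds of a given dimension lie in finitely many complex cobordism classes.
\end{Main}

For $b_2\ge5$, finiteness even of deformation types follows from the recent proofs of the SYZ conjecture together with the boundedness theorem of Engel, Filipazzi, Greer, Mauri and Svaldi; see \cite[Corollary 1.3]{EM}. What is new in Theorem \ref{D} is that it is explicit and that it includes $b_2=3,4$.

\subsection*{Method}
We combine two known tools. One is Verbitsky's Lefschetz theory for the cohomology of hyperholomorphic bundles \cite{Ver}. The other is Kapranov's description \cite{Kap} of Rozansky--Witten theory, in which the Atiyah class is a Lie bracket on $T[-1]$.

The first tool gives a Hermitian form of Lorentzian signature on $H^2(X,\End T)$. The second gives a Casimir element $K$ in this space. We prove that $K$ has positive square, which is Theorem \ref{B}. A non-zero class in $H^1(X,\Sym^2T)$ would produce a non-zero null vector orthogonal to $K$, which is impossible. The obstruction statement comes from a Pfaffian identity.

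\section{A Hodge index theorem for tensor bundles}

\subsection{Conventions}
Fix a hyper-K\"ahler metric, with holonomy $\mathrm{Sp}(n)$, and a parallel complex structure $J$ anticommuting with the given one. All $L^2$ norms use the volume form scaled to have total mass $1$.

Let $j$ be complex conjugation followed by the action of $J$. It acts on $T$, on $\Omega$, on $(0,q)$-forms and on their tensor products. It is parallel, antilinear, isometric and multiplicative. \emph{From now on $\bar x$ means $jx$.} On $T$ and on $\Lambda^{0,1}$ we have $j^2=-1$.

A \emph{tensor bundle} $F$ is a $j$-stable parallel subbundle of a tensor product of copies of $T$ and $\Omega$. It has a Hermitian metric $\langle\ ,\ \rangle$, linear in the first variable. It also has a parallel, hence holomorphic, bilinear form $(\ ,\ )$ defined by
\[
(f,\bar g)=\langle f,g\rangle .
\]
On $T$ this is a holomorphic symplectic form, which we call $\sigma$.

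Let $e_i$ and $e^i$ be local frames of $T$ with $\sigma(e_i,e^k)=\delta_{ik}$. Repeated frame indices are summed. The tensor $e_i\otimes e^i$ is global, holomorphic and antisymmetric. We have
\[
v=\sigma(v,e^i)e_i=\sigma(e_i,v)e^i,\qquad \tr M=\sigma(Me_i,e^i),\qquad(\phi,\psi)=\phi(e_i)\psi(e^i)
\]
for $v\in T$, $M\in\End T$ and $\phi,\psi\in\Omega$.

For $M\in\End F$ let $M^t$ be the adjoint with respect to $(\ ,\ )$. The Hermitian adjoint of $M$ is $\bar M^t$, so the bilinear form on $\End F$ is $(M,M')=\tr(MM'^t)$. We identify $M\in\End T$ with the bilinear form $\sigma(M\cdot,\cdot)$. Then
\begin{equation}\label{split}
\End T=\cE_+\oplus\cE_-,\qquad\cE_\pm=\{M:M^t=\pm M\},\qquad \cE_+\cong\Omega^2,\quad\cE_-\cong\Sym^2T .
\end{equation}

We apply this notation to cohomology classes. A formula involving several classes means their cup product, in the order written, followed by the indicated map of bundles. Letters $u,v,w,z$ label tensor slots. One may therefore compute as with tensors whose coefficients are graded commutative. For example, if $M\in H^p(\End F)$ and $M'\in H^q(\End F)$, then $MM'$ is the Yoneda product and
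\begin{equation}\label{signs}
(MM')^t=(-1)^{pq}M'^tM^t,\qquad\tr(MM')=(-1)^{pq}\tr(M'M).
\end{equation}

\subsection{The index theorem}
Choose a local unitary frame $\theta^1,\bar\theta^1,\dots,\theta^n,\bar\theta^n$ of $\Lambda^{0,1}$ and put
\[
s=\sum_a\theta^a\wedge\bar\theta^a .
\]
This is a global parallel $(0,2)$-form with $\bar s=s$, and $H^*(X,\cO)=\C[s]/(s^{n+1})$. Let $L=s\wedge{}$ and $\Lambda=L^*$. Then $[\Lambda,L]=n-q$ on $(0,q)$-forms. Write $\cH^q(F)\cong H^q(X,F)$ for the space of harmonic forms.

The next statement is part of Verbitsky's theory \cite{Ver}. We include a proof.

\begin{Prop}\label{commute}
The Dolbeault Laplacian $\Delta$ of a tensor bundle $F$ commutes with $L$, $\Lambda$ and $j$. The space $H^0(F)$ consists of the parallel sections, that is, of the $\mathrm{Sp}(n)$-invariants in a fibre.
\end{Prop}

\begin{proof}
The canonical bundle has a parallel trivialization, so $\sqrt2(\bar\partial+\bar\partial^*)$ is the Dirac operator twisted by $F$. The scalar curvature vanishes, and the curvature tensor lies in $\mathfrak{sp}(n)\otimes_{\mathbb R}\mathfrak{sp}(n)$. Clifford multiplication by an element of $\mathfrak{sp}(n)\subset\mathfrak{su}(2n)$ is a real multiple of its natural action on $\Lambda^{0,*}$. So the twisted Lichnerowicz formula \cite[Theorem II.8.17]{LM} has the form
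\[
2\Delta=\nabla^*\nabla+\sum_k X_k\otimes Y_k ,
\]
where at each point $X_k,Y_k\in\mathfrak{sp}(n)$ act naturally on $\Lambda^{0,*}$ and on $F$. Both terms commute with $L$, $\Lambda$ and $j$. The second term vanishes in degree $0$.
\end{proof}

Thus $x\mapsto\bar x$ acts on cohomology through harmonic representatives. It is compatible with cup products. To see this, write $\bar\partial_j=j\bar\partial j^{-1}$. Harmonic forms $x,y$ are closed for both $\bar\partial$ and $\bar\partial_j$, since $j$ preserves harmonicity. Their cup product is represented by the harmonic projection of $x\wedge y$, and $j$ commutes with wedge products and with this projection.

Since $n\ge2$, we have $s^2\neq0$. Define sesquilinear forms $h$ on $H^1(F)$ and $Q$ on $H^2(F)$ by
\[
(x,\bar y)=h(x,y)\,s\quad(x,y\in H^1(F)),\qquad (x,\bar y)=Q(x,y)\,s^2\quad(x,y\in H^2(F)).
\]

\begin{Prop}\label{index}
Let $F$ be a tensor bundle.
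\begin{enumerate}
\item The form $h$ is positive definite. For harmonic $x$ we have $h(x,x)=\|x\|^2/n$.
\item The form $Q$ is Hermitian. It is positive definite on $sH^0(F)$ and negative definite on the $Q$-orthogonal complement of $sH^0(F)$.
\end{enumerate}
\end{Prop}

\begin{proof}
The class of a closed $(0,2k)$-form is its $L^2$-projection to $\C s^k$. If $x=\sum x_\mu\otimes f_\mu$ in a unitary frame of $F$, then $(x,\bar x)=\sum x_\mu\wedge\bar x_\mu$. For a $(0,1)$-form $\xi$, the pointwise projection of $\xi\wedge\bar\xi$ to $\C s$ is $|\xi|^2s/n$. This proves (1).

By Proposition \ref{commute}, $\cH^2(F)=s\cH^0(F)\oplus\ker\Lambda$, and forms in $\ker\Lambda$ are pointwise primitive. Let $\eta$ be a primitive $(0,2)$-form at a point. Then $s\wedge\eta$ is orthogonal to $s^2$, and the projection of $\eta\wedge\bar\eta$ to $\C s^2$ is
\[
-\frac{|\eta|^2}{n(n-1)}\,s^2 .
\]
Indeed, primitive $2$-forms are an irreducible representation of $\mathrm{Sp}(n)$, so it suffices to check $\eta=\theta^1\wedge\theta^2$. In that case $\eta\wedge\bar\eta=-\theta^1\wedge\bar\theta^1\wedge\theta^2\wedge\bar\theta^2$.

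So the two summands are $Q$-orthogonal and $Q$ is negative definite on $\ker\Lambda$. Finally, $Q(sf,sf)=|f|^2$ for a parallel section $f$.
\end{proof}

If $F$ is irreducible under $\mathrm{Sp}(n)$, then $H^0(\End F)=\C$, so $Q$ is Lorentzian on $H^2(\End F)$. For $x,y\in H^2(\End F)$ this gives
\begin{equation}\label{lorentz}
Q(x,x)>0\ \Longrightarrow\ x^\perp\text{ is negative definite and }Q(x,x)Q(y,y)\le|Q(x,y)|^2 .
\end{equation}
Also $H^0(\cE_-)=0$, so $Q$ is negative definite on $H^2(\cE_-)$.

\subsection{The Pfaffian identity}
Let $M=M^t$ be an $N\times N$ matrix with entries in a commutative $\C$-algebra, viewed also as a $2$-form. Since the square of the Pfaffian is the determinant,
\begin{equation}\label{pf}
(\sigma+tM)^{\wedge n}=\exp\Bigl(\sum_{k\ge1}\frac{(-1)^{k-1}}{2k}\tr(M^k)\,t^k\Bigr)\,\sigma^{\wedge n}.
\end{equation}
In particular the exponential is a polynomial in $t$ of degree at most $n$. Applied pointwise to Dolbeault representatives, \eqref{pf} holds for even classes in $H^*(\cE_+)$. It also holds for even elements after adjoining auxiliary odd variables.

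\section{The Casimir class: proof of Theorem \ref{B}}

\subsection{The Atiyah class}
The curvature form of $T$ defines the Atiyah class in $H^1(\Omega\otimes\End T)$. It is non-zero because $c_2\ne0$. The curvature form is harmonic, since the metric is K\"ahler and Ricci-flat. It is also real and $J$-invariant, hence fixed by $j$. Let $\alpha$ be the positive real multiple of its class with $h(\alpha,\alpha)=1$. Thus
\[
\bar\alpha=\alpha,\qquad(\alpha,\alpha)=s .
\]
Write $\alpha_u$ for the endomorphism attached to the slot $u$. The K\"ahler condition gives $\alpha_uv=\alpha_vu$, and $\nabla\sigma=0$ gives $\alpha_u^t=-\alpha_u$. So
\[
\alpha(u,v,w):=\sigma(\alpha_uv,w)
\]
is totally symmetric.

Let $\alpha^F_u$ denote the induced action on a tensor bundle $F$. If $x$ is a $\bar\partial$-closed $F$-valued $(0,q)$-form, then the curvature of $F$ applied to $x$ equals $\bar\partial(\nabla^{1,0}x)$. Hence, as in \cite{Kap},
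\begin{equation}\label{natural}
\alpha^F_u\,x=0\quad\text{in }H^{q+1}(\Omega\otimes F),\qquad\text{for all }x\in H^q(F).
\end{equation}
For $x=M\in H^q(\End T)$ and for $x=\alpha$ this says, respectively,
\begin{gather}
\alpha_uM=(-1)^qM\alpha_u,\label{central}\\
\alpha_u\alpha_vw+\alpha_v\alpha_uw+\alpha_w\alpha_uv=0.\label{jacobi}
\end{gather}

Define $R\in H^2(\Sym^2\Omega\otimes\Sym^2\Omega)$ by
\begin{equation}\label{R}
R(u,v,w,z)=\alpha(u,v,e_i)\,\alpha(w,z,e^i)=\sigma(\alpha_uv,\alpha_wz)=\sigma(\alpha_w\alpha_uv,z).
\end{equation}
In the last equality, the sign from $\alpha_w^t=-\alpha_w$ cancels the sign from exchanging two odd classes.

For any tensor $S\in\Sym^2\Omega\otimes\Sym^2\Omega$ put $(\Ric S)(u,w)=S(u,e_i,w,e^i)$. The \emph{Casimir class} is $K=\Ric R$. As a bilinear form and as an endomorphism, it is
\begin{equation}\label{K}
K(u,w)=\alpha(u,e_a,e_b)\,\alpha(w,e^a,e^b)=-\tr(\alpha_u\alpha_w),\qquad K=\alpha_{e^i}\alpha_{e_i}.
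\end{equation}
Thus $K\in H^2(\cE_+)$, $\bar K=K$ and $\tr K=(\alpha,\alpha)=s$. By Chern--Weil theory, $c_2=\lambda K$ in $H^2(\Omega^2)$ for a constant $\lambda\ne0$.

\begin{Prop}\label{QK}
We have $\tr(K^2)=\kappa s^2$. Equivalently, $Q(K,K)=\kappa$.
\end{Prop}

\begin{proof}
Write $\tr(K^2)=\kappa's^2$. The coefficients of $t$ and $t^2$ in \eqref{pf}, for $M=K$, give
\[
c_2\,\sigma^{n-1}=\frac{\lambda}{2n}\,s\,\sigma^n,\qquad c_2^2\,\sigma^{n-2}=\frac{\lambda^2(1-2\kappa')}{4n(n-1)}\,s^2\sigma^n .
\]
Put $I=\int_X\sigma^ns^n\neq0$ and $q_0=q(\sigma+s)\neq0$. The Fujiki relations for $x=\sigma+s$ read
\begin{equation}\label{fujiki}
\begin{gathered}
C(1)\,q_0^n=\binom{2n}nI,\qquad C(c_2)\,q_0^{n-1}=\binom{2n-2}{n-1}\frac{\lambda I}{2n},\\
C(c_2^2)\,q_0^{n-2}=\binom{2n-4}{n-2}\frac{\lambda^2(1-2\kappa')I}{4n(n-1)} .
\end{gathered}
\end{equation}
Therefore $C(c_2^2)=(1-2\kappa')D$. The formula of Hitchin--Sawon and Nieper-Wi\ss kirchen gives
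\[
7C(c_2^2)-4C(c_4)=5D;
\]
see \cite[Corollary 2.6]{BS}. Since $24\ch_4=2c_2^2-4c_4$, we obtain $24\,C(\ch_4)=5D-5C(c_2^2)=10\kappa'D$. Comparing with \eqref{kappa} gives $\kappa'=\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
We compute $(R,R)$ in two ways. By definition,
\[
(R,R)=\alpha(e_a,e_b,e_i)\,\alpha(e_c,e_d,e^i)\,\alpha(e^a,e^b,e_k)\,\alpha(e^c,e^d,e^k).
\]
Exchange the two middle factors, which are odd, and use \eqref{K}. This gives
\begin{equation}\label{RR}
(R,R)=-K(e_i,e_k)K(e^i,e^k)=-(K,K)=-\kappa s^2 .
\end{equation}

Next we split off the trace-free part of $R$, as one does to define the Weyl tensor. For a $2$-form $\beta$, define $\widehat\beta\in\Sym^2\Omega\otimes\Sym^2\Omega$ by
\[
\widehat\beta(u,v,w,z)=\beta(u,w)\sigma(v,z)+\beta(v,w)\sigma(u,z)+\beta(u,z)\sigma(v,w)+\beta(v,z)\sigma(u,w).
\]
Direct contraction gives, for any $S\in\Sym^2\Omega\otimes\Sym^2\Omega$,
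\begin{equation}\label{hat}
(S,\widehat\beta)=4(\Ric S,\beta),\qquad\Ric\widehat\beta=(N+2)\beta+(\tr\beta)\,\sigma .
\end{equation}
Here $\sigma$ corresponds to $\id\in\End T$, so $\tr\sigma=N$ and $(\beta,\sigma)=\tr\beta$. Take
\[
\beta=\frac1{N+2}\Bigl(K-\frac{s\sigma}N\Bigr)+\frac{s\sigma}{2N(N+1)},\qquad W=R-\widehat\beta .
\]
By \eqref{hat}, $\Ric\widehat\beta=K$. Hence $\Ric W=0$ and $(W,\widehat\beta)=0$. Moreover
\[
(\widehat\beta,\widehat\beta)=4(K,\beta)=\Bigl(\frac{4(\kappa-1/N)}{N+2}+\frac2{N(N+1)}\Bigr)s^2 .
\]
Since $\bar W=W$, subtracting this from \eqref{RR} gives
\[
Q(W,W)=-\frac{N+6}{N+2}\,\kappa+\frac2{(N+1)(N+2)} .
\]

The representation $\Sym^2\C^N$ of $\mathrm{Sp}(n)$ is irreducible and self-dual. So $H^0(\Sym^2\Omega\otimes\Sym^2\Omega)$ is spanned by $\widehat\sigma$. By \eqref{hat}, $W$ is $Q$-orthogonal to $s\widehat\sigma$. Proposition \ref{index} now gives $Q(W,W)\le0$, that is,
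\[
\kappa\ge\frac2{(N+1)(N+6)}=\frac1{(2n+1)(n+3)} .
\]
This proves Theorem \ref{B}.\qed

\section{Deformations of $T$: proof of Theorem \ref{A}}

Note that $\bar{\bar M}=-M$ for $M\in H^1(\End T)$.

\subsection{First-order deformations}
Let $A\in H^1(\cE_-)$. By \eqref{signs} and \eqref{central},
\[
(A\alpha_u)^t=-\alpha_uA=A\alpha_u .
\]
So the class $\sigma(A\alpha_uv,w)\in H^2(\Omega^{\otimes3})$ is antisymmetric in $v,w$. It is also symmetric in $u,v$. These two transpositions are conjugate in $\mathfrak S_3$ and generate it, so the class is zero. Thus $A\alpha_u=0$, and \eqref{K} gives
\[
AK=0 .
\]

Put $P=\bar AA\in H^2(\End T)$. Then $P^t=-A\bar A=\bar P$, so $\bar P^t=P$ and $Q(P,P)s^2=\tr(P^2)$. Transposition gives
\[
\tr(P^2)=\tr\bigl((P^t)^2\bigr)=\tr(A\bar AA\bar A).
\]
Moving the first odd factor to the end gives
\[
\tr(P^2)=\tr(\bar AA\bar AA)=-\tr(A\bar AA\bar A).
\]
Hence $Q(P,P)=0$. Also $Q(P,K)s^2=\tr(\bar AAK)=0$.

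By Theorem \ref{B} and Proposition \ref{QK}, $Q(K,K)>0$. So \eqref{lorentz} forces $P=0$. But
\[
\tr P=-\tr(A\bar A)=\tr(A\bar A^t)=h(A,A)\,s .
\]
Therefore $A=0$. By \eqref{split}, $\Ext^1(T,T)=H^1(\cE_+)\cong H^1(\Omega^2)$. This has dimension $b_3/2$ because $H^{3,0}(X)=0$. Part (1) is proved.

\subsection{Every non-zero class is obstructed}
Let $\gamma\in H^1(\cE_+)$ satisfy $\gamma^2=0$. Then $\bar\gamma^2=0$ as well. Put $U=\gamma\bar\gamma+\bar\gamma\gamma$. We have $U^t=-U=\bar U$, so
\[
Q(U,U)s^2=\tr(U^2)=\tr(\gamma\bar\gamma\gamma\bar\gamma)+\tr(\bar\gamma\gamma\bar\gamma\gamma)=0
\]
by \eqref{signs}. Since $Q$ is negative definite on $H^2(\cE_-)$, we get $U=0$.

So $\gamma$ and $\bar\gamma$ anticommute, and any product of three of them vanishes. The class $\Psi=\gamma\bar\gamma$ satisfies $\Psi^t=-\bar\gamma\gamma=\Psi$. Its trace is
\[
\psi:=\tr\Psi=h(\gamma,\gamma)\,s .
\]
The traces of $\gamma$ and $\bar\gamma$ lie in $H^1(\cO)=0$.

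Adjoin two odd variables $\xi,\xi'$, which anticommute with each other and with odd classes. Consider the even self-adjoint element
\[
M=\xi\gamma+\xi'\bar\gamma+\Psi .
\]
Then $\tr M=\psi$, $M^2=-2\xi\xi'\Psi$ and $M^3=0$. So the exponential in \eqref{pf} equals
\[
e^{t\psi/2}\Bigl(1+\frac{t^2}2\,\xi\xi'\psi\Bigr).
\]
It has degree at most $n$ in $t$. Its coefficient of $t^{n+1}\xi\xi'$ is $(\psi/2)^n/(n-1)!$, so $\psi^n=0$. Since $s^n\ne0$, we conclude that $h(\gamma,\gamma)=0$ and $\gamma=0$.

The space $\Def(T)$ is the zero scheme of the Kuranishi map, a holomorphic germ $\Ext^1(T,T)\to\Ext^2(T,T)$. This map has no linear term, and its quadratic term is the Yoneda square. We have shown that the components of the quadratic term have no common non-trivial zero. So the tangent cone of $\Def(T)$ has dimension zero, and hence so does $\Def(T)$. It is reduced exactly when its tangent space $\Ext^1(T,T)$ vanishes. Part (2) is proved.

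\subsection{The known deformation types}
For the types $\mathrm{K3}^{[n]}$, $\mathrm{OG6}$ and $\mathrm{OG10}$ we have $b_3=0$ \cite{GS,MRS,dCRS}, so (1) applies.

Let $X$ be of $\mathrm{Kum}_n$-type. Then $b_2=7$ and $b_3=8$ \cite{GS}. Put $V=H^1(\Omega^2)$, of dimension $4$. It suffices to show that
\[
U\colon\Sym^2V\to\Ext^2(T,T),\qquad\gamma_1\cdot\gamma_2\mapsto U_{12}:=\gamma_1\gamma_2+\gamma_2\gamma_1,
\]
is injective. Indeed, the ideal $\mathfrak a\subset\mathfrak m^2$ of $\Def(T)$ then satisfies $\mathfrak a+\mathfrak m^3=\mathfrak m^2$, so $\mathfrak a=\mathfrak m^2$ by Nakayama's lemma.

By the theorem of Looijenga--Lunts and Verbitsky \cite[\S4]{LL}, the Lie algebra $\mathfrak{so}(H^2(X,\C))=\mathfrak{so}_7$ acts on $H^*(X,\C)$ by degree-preserving derivations. It contains the operator acting as $p-q$ on $H^{p,q}$. This operator has no kernel on the $8$-dimensional space $H^3$, so $H^3$ is the spin representation.

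The subalgebra $\mathfrak g=\mathfrak{so}(H^{1,1})=\mathfrak{so}_5\cong\mathfrak{sp}_4$ preserves bidegrees and kills $\sigma$ and $s$. It acts on $V$ by the standard representation of $\mathfrak{sp}_4$. In particular $\Sym^2V$ is irreducible.

Since $\mathfrak g$ commutes with $\sigma\wedge{}$ and preserves bidegrees, it commutes with the dual Lefschetz operator $\Lambda_\sigma$. This operator is induced by contraction with the bivector dual to $\sigma$. On $\cE_+=\Omega^2$ we have
\[
\Lambda_\sigma M=\tfrac12\tr M,\qquad
\Lambda_\sigma(M\wedge M')=\tfrac12(\tr M)M'+\tfrac12(\tr M')M-(MM'+M'M).
\]
To check the second formula, take $M=M'$ diagonal and polarize. So the trace and the graded Jordan product on $H^*(\cE_+)$ are $\mathfrak g$-equivariant. For $\gamma_a,\gamma_b\in V$ this product is $\Psi_{ab}=\gamma_a\gamma_b-\gamma_b\gamma_a$. Hence $\tr(\Psi_{ab}\Psi_{cd})$ is a $\mathfrak g$-invariant $4$-linear form on $V$.

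Write $[abcd]=\tr(\gamma_a\gamma_b\gamma_c\gamma_d)$. By \eqref{signs}, $[bcda]=-[abcd]$ and $[dcba]=[abcd]$. Expanding gives
\begin{align*}
\tr(U_{12}U_{34})&=2[1234]+2[1243],\\
\tr(\Psi_{13}\Psi_{24})&=2[1243]+2[1324],\\
\tr(\Psi_{14}\Psi_{23})&=2[1234]-2[1324].
\end{align*}
The first line is the sum of the other two. So the bilinear form $\tr(U(\cdot)U(\cdot))$ on $\Sym^2V$ is $\mathfrak g$-invariant. It is non-zero, because for $\gamma\ne0$ part (2) gives
\[
\tr(\gamma^2\bar\gamma^2)=-Q(\gamma^2,\gamma^2)s^2\ne0 .
\]
By irreducibility the form is non-degenerate. So $U$ is injective, and part (3) is proved.\qed

\section{Betti numbers: proof of Theorem \ref{C}}

For a tensor bundle $F$ put $K_F=\alpha^F_{e^i}\alpha^F_{e_i}\in H^2(\End F)$. Then $K_F=K_F^t=\bar K_F$. Define real numbers $t_1(F)$ and $t_2(F)$ by
\[
\tr K_F=t_1(F)\,s,\qquad\tr(K_F^2)=t_2(F)\,s^2 .
\]

\begin{Prop}\label{h1}
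If $F$ is an irreducible tensor bundle of rank $r$, then
\[
\bigl(r+\dim H^1(F)\bigr)\,t_2(F)\le t_1(F)^2 .
\]
\end{Prop}

\begin{proof}
Identify $F\otimes F$ with $\End F$ by sending $f\otimes g$ to $v\mapsto f\,(v,g)$. This is an isometry commuting with $j$. Let $x_1,\dots,x_m$ be an $h$-orthonormal basis of $H^1(F)$. Then $\bar x_1,\dots,\bar x_m$ is also orthonormal. Put
\[
\Pi=\sum_k x_k\otimes\bar x_k\in H^2(\End F).
\]
Exchanging two odd factors gives $Q(x\otimes y,x'\otimes y')=-h(x,x')h(y,y')$. So $Q(\Pi,\Pi)=-m$. Also $\tr\Pi=ms$, so $Q(\Pi,s\id)=m$. By \eqref{natural} we have $K_Fx_k=0$, so $Q(\Pi,K_F)=0$.

Thus $x=s\id+\Pi$ satisfies $Q(x,x)=r+m>0$ and $Q(x,K_F)=t_1(F)$. Since $Q(K_F,K_F)=t_2(F)$, the claim follows from \eqref{lorentz}.
\end{proof}

For $F=T$ we have $\dim H^1(T)=b_2-2$, and we recover the inequality of \cite{Guan,Saw,BS}:
\begin{equation}\label{b2}
(b_2+2n-2)\,\kappa\le1 .
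\end{equation}
With Theorem \ref{B}, this gives $b_2\le(2n+1)(n+3)-2n+2=2n^2+5n+5$.

Now write $\bigwedge^2T=\cO\oplus F$. The bundle $F$ is irreducible of rank $(n-1)(2n+1)$, and $\dim H^1(F)=b_3/2$. Since $K_{\cO}=0$, we may compute $t_1(F)$ and $t_2(F)$ on $\bigwedge^2T$. On $T\otimes T$ we have
\[
K_{T\otimes T}=S+2Z,\qquad S=K\otimes1+1\otimes K,\qquad Z=\alpha_{e^i}\otimes\alpha_{e_i}.
\]
By \eqref{central}, $S$ and $Z$ commute. Let $\tau$ exchange the two factors of $T\otimes T$, so that $\tr(\tau(M\otimes M'))=\tr(MM')$. Omitting powers of $s$, the traces are
\[
\begin{array}{c|ccccc}
 & S&Z&S^2&SZ&Z^2\\\hline
\tr(\,\cdot\,)&2N&0&2N\kappa+2&0&-\kappa\\
\tr(\tau\,\cdot\,)&2&1&4\kappa&2\kappa&\kappa/2
\end{array}
\]
All entries but the last follow from \eqref{K}, from $\tr\alpha_u=0$, and from
\[
Z^2=-\alpha_{e^i}\alpha_{e^k}\otimes\alpha_{e_i}\alpha_{e_k}.
\]

The last entry is $-\vartheta$, where $\vartheta=\tr(\alpha_{e^i}\alpha_{e^k}\alpha_{e_i}\alpha_{e_k})$. To compute it, put $Y_{u,v}=\alpha_u\alpha_v+\alpha_v\alpha_u$. Then $Y_{u,v}^t=-Y_{u,v}$, and \eqref{jacobi} and \eqref{R} give $\sigma(Y_{u,v}w,z)=-R(u,v,w,z)$. By \eqref{RR},
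\[
\kappa s^2=-(R,R)=\tr(Y_{e^i,e^k}Y_{e_i,e_k})=2\vartheta+2\tr(\alpha_{e^i}K\alpha_{e_i})=2\vartheta+2\kappa s^2 .
\]
So $\vartheta=-\kappa s^2/2$, as claimed.

The trace on $\bigwedge^2T$ is half the difference of the two rows. Hence $t_1(F)=N-2$ and $t_2(F)=1+(N-9)\kappa$. Proposition \ref{h1} becomes
\begin{equation}\label{b3}
\Bigl((n-1)(2n+1)+\frac{b_3}2\Bigr)\bigl(1+(2n-9)\kappa\bigr)\le(2n-2)^2 .
\end{equation}
This is an equality for both $\mathrm{K3}^{[2]}$ ($\kappa=1/25$, $b_3=0$) and $\mathrm{Kum}_2$ ($\kappa=1/9$, $b_3=8$).

For $n\ge5$, the second factor in \eqref{b3} exceeds $1$ by Theorem \ref{B}. By \eqref{b2}, it is at least $(b_2+1)/(b_2+4)$ for $n=3$, and at least $(b_2+5)/(b_2+6)$ for $n=4$. This gives the three bounds on $b_3$. Since $b_2\ge3$, they imply $b_3<4n^2$ for all $n\ge3$.

Finally suppose $b_3\ne0$. By Voisin \cite{Voi} (see also \cite[\S3]{FWWZ}), we have $b_3\ge2^{\lfloor(b_2-1)/2\rfloor}$, and $b_3\ge2^{b_2/2}$ if $4$ divides $b_2$. The first inequality gives $b_2<6+4\log_2n$ for $n\ge3$. If $n=3$ and $b_2\ge8$, the two inequalities give $b_3\ge16$, which contradicts $b_3\le4+96/9$. This proves Theorem \ref{C}.\qed

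\section{Chern numbers: proof of Theorem \ref{D}}

The point is that cup product with $\alpha$ is bounded in $L^2$ by a constant that depends only on $n$.

Let $F=\Sym^3\Omega\subset\Omega^{\otimes3}$, of rank $r=\binom{2n+2}3$. We identify $\alpha$ with its harmonic representative in $\cH^1(F)$. For a tensor bundle $G$, let
\[
\varepsilon\colon\cH^q(G)\to\cH^{q+1}(F\otimes G)
\]
be the cup product with $\alpha$.

\begin{Prop}\label{bounded}
For every $G$, every $0\le q\le n$ and every $x\in\cH^q(G)$,
\[
\|\varepsilon x\|^2\le n(r+1)^q\,\|x\|^2 .
\]
\end{Prop}

\begin{proof}
For a $(0,1)$-form $\xi$, let $e(\xi)=\xi\wedge{}$. Checking on the frame $\theta^a,\bar\theta^a$ gives
\begin{equation}\label{doublet}
[\Lambda,e(\xi)]=e(\bar\xi)^* .
\end{equation}
Write $\alpha=\sum a_\mu\otimes f_\mu$ in a unitary frame of $F$. Consider the pointwise operators
\[
x\mapsto\sum_\mu e(a_\mu)x\otimes f_\mu,\qquad\sum_\mu y_\mu\otimes f_\mu\mapsto\sum_\mu e(\bar a_\mu)y_\mu ,
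\]
where $x$ and $y_\mu$ are $G$-valued forms. The first, followed by harmonic projection, is $\varepsilon$. The second, followed by harmonic projection, is a map
\[
\delta\colon\cH^{q-1}(F\otimes G)\to\cH^q(G).
\]
It is the cup product with $\bar\alpha=\alpha$, followed by the contraction $F\otimes F\to\cO$.

Since $\sum\bar a_\mu\wedge a_\mu$ represents $-(\alpha,\bar\alpha)=-s$, associativity of the cup product gives $\delta\varepsilon=-L$. Since $\Lambda$ commutes with harmonic projection, \eqref{doublet} gives $[\Lambda,\varepsilon]=\delta^*$ and $[\Lambda,\delta]=-\varepsilon^*$. Taking the commutator of $\Lambda$ with $\delta\varepsilon=-L$, we obtain
\begin{equation}\label{recursion}
\varepsilon^*\varepsilon=\delta\delta^*+(n-q)\qquad\text{on }\cH^q(G).
\end{equation}

We induct on $q$, for all $G$ at once. For $q=0$ we have $\delta^*=0$, and \eqref{recursion} gives the claim. Let $q\ge1$. The contraction $F\otimes F\to\cO$ has norm $\sqrt r$. So the inductive hypothesis for $F\otimes G$ gives $\|\delta\|^2\le rn(r+1)^{q-1}$. By \eqref{recursion},
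\[
\|\varepsilon\|^2\le rn(r+1)^{q-1}+n\le n(r+1)^q.\qedhere
\]
\end{proof}

Let $x=\varepsilon^n(1)$ be the harmonic representative of $\alpha^{\otimes n}$. Since $r+1\le3n^3$ for $n\ge2$, Proposition \ref{bounded} gives
\begin{equation}\label{xnorm}
\|x\|^2\le n^n(3n^3)^{n(n-1)/2}.
\end{equation}

Put $p_k=k!\ch_k$. By Chern--Weil theory there is a constant $\mu$ with $p_k=\pm\mu^k\tr(\alpha^{\wedge k})$ for all $k$, where $\alpha^{\wedge k}\in H^k(\Omega^k\otimes\End T)$. We have $p_2=-2c_2=-2\lambda K$, and \eqref{K} gives $\tr(\alpha^{\wedge2})=\pm2K$. So $|\mu|^2=|\lambda|$.

Fix positive integers with $k_1+\dots+k_l=N$. Using a unitary symplectic frame $e_1,\dots,e_N$, define a parallel linear form $\Phi$ on $(\Omega\otimes\End T)^{\otimes N}$ by
\[
\Phi\Bigl(\bigotimes_{a}\phi_a\otimes M_a\Bigr)=\det\bigl(\phi_a(e_b)\bigr)\,\tr(M_1\cdots M_{k_1})\cdots\tr(M_{N-k_l+1}\cdots M_N).
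\]
Its norm is $(N!\,N^N)^{1/2}\le N^N$. Write $\Phi(\alpha^{\otimes N})=\varphi\,s^n/n!$ with $\varphi\in\C$. With $I=\int_X\sigma^ns^n$ as before,
\begin{equation}\label{pnumber}
\Bigl|\int_Xp_{k_1}\cdots p_{k_l}\Bigr|=|\varphi|\,\frac{|\lambda^nI|}{(n!)^2}.
\end{equation}

The class $\alpha^{\otimes N}$ is represented by $x\wedge x$. The form $s^n/n!$ has length $1$, and the wedge pairing $\Lambda^{0,n}\times\Lambda^{0,n}\to\Lambda^{0,2n}$ has operator norm $1$. As a bilinear form on $(\Omega\otimes\End T)^{\otimes n}$, $\Phi$ has operator norm at most $N^N$. So $|\Phi(x\wedge x)|\le N^N|x|^2$ pointwise, and
\begin{equation}\label{phi}
|\varphi|\le N^N\|x\|^2 .
\end{equation}

The Hitchin--Sawon formula \cite{HS}, in the form given after \cite[Theorem 2.5]{BS}, says that
\[
\int_X\td^{1/2}=\frac{C(1)}{(2n)!}\Bigl(\frac{(2n-1)\,C(c_2)}{12\,C(1)}\Bigr)^n>0 .
\]
By \eqref{fujiki}, this equals $(\lambda/48)^nI/(n!)^2$. Combining this with \eqref{xnorm}, \eqref{pnumber} and \eqref{phi}, we get
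\begin{align*}
\Bigl|\int_Xp_{k_1}\cdots p_{k_l}\Bigr|
&\le48^n(2n)^{2n}n^n(3n^3)^{n(n-1)/2}\int_X\td^{1/2}\\
&=64^n(3n^3)^{n(n+1)/2}\int_X\td^{1/2}.
\end{align*}

By Newton's formula, $c_k$ is the average over $\pi\in\mathfrak S_k$ of $\operatorname{sgn}(\pi)\prod p_{|\zeta|}$, where $\zeta$ runs over the cycles of $\pi$. So every Chern number is an average of numbers $\pm\int_Xp_{k_1}\cdots p_{k_l}$, and satisfies the same bound. Jiang proved that $\int_X\td^{1/2}<1$ for $n\ge2$ \cite[\S5]{Jia}. Finally, Chern numbers are integers and determine the complex cobordism class. This proves Theorem \ref{D}.\qed

\end{document}
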